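# Finite time blow-up without forcing for SQG with fractional diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth finite energy solutions of the dissipative surface quasi-geostrophic equation on the plane can blow up in finite time, with no external force, when the order of the diffusion is small enough.

## 1. Introduction

We study the dissipative surface quasi-geostrophic equation
$$\partial_t\theta+u\cdot\nabla\theta+\nu\Lambda^\alpha\theta=0,\qquad u=R\theta:=\nabla^\perp\Lambda^{-1}\theta,\qquad x\in\mathbb R^2,\tag{1.1}$$
where $\Lambda=(-\Delta)^{1/2}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\nu>0$. Its inviscid version was proposed in [CMT] as a model for singularity formation in the 3D Euler equations. Weak solutions exist globally [R]. Smooth solutions are global for $\alpha>1$ [CW] and for $\alpha=1$ [KNV, CV, CVi].

### 1.1. Regularity and singularities in the super-critical regime

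For $0<\alpha<1$ the equation is locally well-posed in $H^\beta$ for $\beta\ge2-\alpha$ [M], and solutions are eventually regular [D, K]. Whether smooth solutions stay smooth has remained open. Córdoba and Martínez-Zoroa [CMZ1] constructed, for $1<\beta<2-\alpha$, small $H^\beta$ data whose solutions are unbounded in $H^\beta$ as $t\to0$. Those solutions are smooth at every positive time.

Singularities have recently been constructed for related equations. With a force, this was done for generalized SQG [CDLM], the porous media equation [CMZ2] and hypodissipative Navier–Stokes [CMZZ]. Without a force, it was done for 3D Euler [O, ABC] and the porous media equation [Z, Da]. The unforced constructions amplify a wave whose frequency is much higher than that of the background. Two things prevent this for (1.1). The symbol of $R$ is odd, so such waves are not amplified. Moreover, diffusion damps a wave of frequency $N$ by $e^{-cN^\alpha}$ before it can be used.

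### 1.2. Main result

**Theorem 1.1.** *There is $\alpha_0>0$ such that, for every $\alpha\in(0,\alpha_0)$ and $\nu>0$, there is $\theta_0\in H^\infty(\mathbb R^2)$ whose smooth solution of (1.1) has a finite maximal time of existence $T^*$. In particular*
$$\int_0^{T^*}\|\nabla\theta(t)\|_{L^\infty}\,dt=\infty .$$

**Remark 1.** By the scaling $\lambda^{\alpha-1}\theta(\lambda^\alpha t,\lambda x)$, both $T^*$ and $\|\theta_0\|_{H^\beta}$ can be made arbitrarily small, for any $0\le\beta<2-\alpha$.

**Remark 2.** The number $\alpha_0$ is very small, and the range $\alpha_0\le\alpha<1$ remains open. The proof is by contradiction and gives no blow-up rate.

### 1.3. Strategy of the proof

The mechanism is a cascade of filament instabilities, of the kind observed numerically by Scott and Dritschel [SD].

We start from the filament $\theta=(\operatorname{arcsinh}x_1)^k$, with $k$ large and even. It carries a wave with a small growth rate $\gamma$. This wave opens a cat's eye of width about $\gamma$ at the origin, where $\theta$ is so flat that it behaves as a passive scalar. The particles there obey $Z''=e^\tau\sin Z$. By a connection formula for Painlevé III, the saddle turns the profile $x_1^k$ into a much thinner and steeper copy of $(\operatorname{arcsinh}x_1)^k$. The process can therefore be repeated.

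Each filament also has instabilities much faster than the one we want. We suppress them by adding one exponentially small jump to the solution before the filament becomes active. A Carleman estimate provides this jump, and a fixed point argument chooses all jumps together. Finally we remove the jumps by solving (1.1) backwards in time. This is possible because they are small enough to survive backward diffusion of small order.

The use of a pseudo-solution follows [CMZ1]. Choosing initial perturbations through a two-point problem in time is an idea of [O]. We also use high order expansions of unstable waves as in [G], Arnold's energy–Casimir form with a parity splitting as in [LZ], and a truncated iteration with exponentially small error as in [N].

### 1.4. Outline of the paper

Section 2 contains the notation and four technical lemmas. Section 3 constructs the pseudo-solution and carries out one step of the cascade. Section 4 proves Theorem 1.1.

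## 2. Technical lemmas

### 2.1. Notation and preliminaries

We fix a small absolute $\epsilon>0$ and then large constants
$$q\ll s\ll K\ll c_1\ll c_2\ll c_3\ll c_4\ll M,$$
each in terms of the previous ones. Let $k\in[c_3M,c_3M+2]$ be even and $j_1=\lfloor K/8\epsilon\rfloor$. Next we choose $\alpha_0$, and finally $\gamma_0$. Put $\gamma_{n+1}=\gamma_n^{1+K/M}$. At level $n$ we write $\gamma=\gamma_n$ and
$$\mathfrak l=\log\tfrac1\gamma,\quad P=\gamma^{-M},\quad\ell=P^{c_2},\quad L=\gamma^{-8K},\quad T=\mathfrak l^4/\gamma,\quad W=\gamma^qP,\quad G=\gamma W/10 .$$
The time $t_*$ is defined by $e^{\gamma t_*/2}=k\mathfrak l$.

We write $a\lesssim b$ if $a\le b$ up to a power of $\mathfrak l$, which may depend on all the constants above. A letter $C$ in an exponent of $\gamma$, $P$, $\Gamma$ or $B$ is absolute, unless a subscript shows otherwise.

All solutions are even in $x$, so the origin is a stagnation point. We freely subtract functions of time from $\theta$ and use moving frames, in which case $u$ includes the motion of the frame. Multiplying $\theta$ and $t$ by constants changes $\nu$, so we may take $\nu$ as small as we like. The *cocycle* of a matrix $A(t)$ is the solution of $\partial_tF(t,\tau)=A(t)F(t,\tau)$, $F(\tau,\tau)=I$.

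Let $\chi$ be a radial Gevrey-2 cutoff of the unit ball. Multiplying the kernels of $\Lambda^{-1}$ and $\Lambda^\alpha$ by $\chi(x/l)$ gives operators $\Lambda_l^{-1}$, $R_l=\nabla^\perp\Lambda_l^{-1}$ and $\Lambda_l^\alpha$ of range $l$.

Throughout Sections 2.2 and 3 we assume, in the units being used,
$$\|\theta(t)\|_{C^{1/2}}\le\gamma^{-C_M}.\tag{2.1}$$
This assumption is recovered in Section 4. It makes $R_l$ bounded on $L^\infty$ up to logarithms, and it turns exponentially small $L^2$ bounds into exponentially small $L^\infty$ bounds.

Given a norm $|\cdot|_*$ on $\mathbb R^2$, let $|\nabla^jf|_*$ be the norm of $\nabla^jf$ as a multilinear form. We write $f\in\mathcal G(|\cdot|_*)$ if $|\nabla^jf|_*\le j!^s$ for all $j\ge\mathfrak l^2$. If also $|f|\le\eta$, the Landau–Kolmogorov inequality gives
$$|\nabla^jf|_*\le\eta\,\big(C(j+\mathfrak l^2+|\log\eta|)\big)^{sj}\qquad(j\ge0).\tag{2.2}$$

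### 2.2. Local approximations

Let $\Gamma\ge1/\gamma$ and $N\ge\mathfrak l^2$. On a time interval starting at $0$ and of length at most $\Gamma$, let $A(t)$ be trace free, with $A$ and its cocycle $F$ bounded by $\Gamma$. Given a norm $|\cdot|_0$ and a range $l$, put
$$|h|_t=\max\Big\{|F(0,t)h|_0,\ \max_{\tau\le t}N^2|F(\tau,t)h|/l\Big\},\qquad\|f\|_j=\sum_{i\le j}\frac{\sup|\nabla^if|_t}{i!^\iota},$$
where $\iota\in\{1,s\}$. Suppose $|h|_t\le|h|/\rho$, and set $B=N^\iota\Gamma\log(l/\rho)$. All lengths lie between fixed powers of $\gamma/N$ and $N/\gamma$. We consider a function $r$ obeying (2.1) and solving, on a large ball,
$$\partial_tr+(Ax+e+R_lr)\cdot\nabla r+\nu\Lambda_l^\alpha r+\mathcal Mr=f,\qquad\operatorname{div}e=0,\quad\nu\le1.\tag{2.3}$$
We assume $\|e\|_N+\|f\|_N\le\eta$ and $B^C\eta\le\rho$, and that one of the following holds.

* **Type I.** $\mathcal Mr=g(t)\cdot R_lr$, with $|g|\le\Gamma$, and $|r|\le\eta$.
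* **Type II.** $\mathcal Mr=U^\flat\cdot\nabla r+R_lr\cdot\nabla\Theta^\flat$. Here $\Theta^\flat$ depends on one linear coordinate and is transported by $Ax$, and $U^\flat$ is a shear along its level lines. Moreover $\|\Theta^\flat\|_N$, $\|U^\flat\|_N$, $|r|$ and $1/\rho$ are at most $\Gamma$, while $l\ge B^C$ and $\int\|\nabla\Theta^\flat\|_\infty dt\le N^{1/2}$.

**Lemma 2.1.** *If $\|r_0\|_N\le\eta$, there is $\tilde r$ with $\tilde r(0)=r_0$ and $\|\tilde r\|_{N/2}\le B^C\eta$ which solves (2.3) up to an error $e^{-cN}$. Suppose that $r$ solves (2.3) in the tube of radius $B^Cl$ around $\tau\mapsto F(\tau,t)x$, and that $|r(0)-r_0|\le e^{-N}$ there. Then $|r-\tilde r|(t,x)\le e^{-cN}$.*

*Proof.* Cut off $e$, $f$ and $r_0$ near the boundary of the ball. The norms $\|\cdot\|_j$ are algebra norms, and the propagator of $\partial_t+Ax\cdot\nabla+\nu\Lambda^\alpha_l$ does not increase them. With a loss of one derivative, $\nabla$ costs $B/\rho$ and $R_l$ costs $CB$.

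In type I we include $\mathcal M$ in the propagator. This adds a Fourier multiplier of modulus one whose Mikhlin constants are at most $\Gamma^C$. Summing over dyadic shells, it costs $B^C$ and one derivative.

In type II a derivative along the level lines costs $B^C/l$, and hence so does $U^\flat\cdot\nabla$. The other term is $\operatorname{div}(\Theta^\flat R_lr)$. It costs $B^C$, and the propagator maps divergences to divergences. It also equals $\pm\partial_{\rm nor}\Theta^\flat\,\partial_{\rm tan}\Lambda_l^{-1}r$, so on a divergence it costs only $B^C/l$. Thus two successive applications of $\mathcal M$ in Duhamel's formula are small.

In both cases two Picard steps halve the difference of consecutive iterates and lose a bounded number of derivatives. We stop after $cN$ steps.

The difference $r-\tilde r$ is transported by the true velocity. Estimate it in $L^2$ with the weight $\exp(-|F(0,t)x-a|/B^Cl)$, truncated at height $e^{-N}$. The terms in which a derivative or a commutator falls on the weight have time integral $O(1)$. So does the term containing $\nabla\tilde r$. In type I, $\mathcal M$ is skew-symmetric. In type II it contributes a factor $e^{CN^{1/2}}$. Gronwall's inequality and (2.1) finish the proof. ∎

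The next lemma propagates Gevrey regularity with no loss beyond the deformation by the flow.

**Lemma 2.2.** *Let $x(t)$ be a particle path of (1.1) on an interval of length at most $\Gamma$, and let $\rho_0\le\Gamma^{-C}$. Assume the following.*

1. *On $B(x(t),1)$, $\theta$ and $u$ are within $\rho_0^2$ of functions $\bar\theta$ and $\bar u$ whose first and second derivatives are at most $\Gamma$.*
2. *The cocycle of $\nabla\bar u(t,x(t))$ is at most $\Gamma$.*
3. *$|\theta(x(t)+h)-\theta(x(t))|\le\Gamma(1+|h|)$ for all $h$.*
4. *$\theta(0)\in\mathcal G(|\cdot|_0)$ on $B(x(0),1)$, where $|h|_0\le|h|/\rho_0$.*

*Then at $x(t)$ we have $\theta(t)\in\mathcal G(|\cdot|_*)$ with*
$$|h|_*\lesssim|F(0,t)h|_0+\rho_0^{-0.995}|h|,$$
*where $F$ is the cocycle of $\nabla u$. The equation is only needed within distance $\rho_0^{1/2}$ of $x(t)$.*

*Proof.* Centre the coordinates at $x(t)$. For $N\ge\mathfrak l^2$ put $\rho=\rho_0N^{1-s}\Gamma^{-2}$ and $l=\rho^{0.99}$. Suppose for the moment that, at each time,
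$$|\theta-\text{an affine function}|\le\eta_l(1+|x|/l)^{3/2},\qquad\eta_l=\rho_0^{-1/10}l^{3/2}.\tag{2.4}$$
Mollify $\theta$ and $u$ at scale $l$. Let $c+g\cdot x$ be the first order Taylor polynomial of the first mollification at $0$, and let $A$ be the gradient of the second. Then $r=\theta-c-g\cdot x$ solves an equation of type I.

The derivatives of order at least two of $e$ and $f$ come from the smooth kernels of $R-R_l$ and $\Lambda^\alpha-\Lambda_l^\alpha$, and are bounded by (2.4). Their affine parts are bounded by testing against the mollifier and its gradient. By (2.2), Lemma 2.1 applies with $\iota=1$, an initial norm $\lesssim N^{s-1}|\cdot|_0$, and $\eta=B^Cl^{-\alpha}\eta_l\le\rho^{1.3}$. It gives a function $\theta_N$ within $e^{-cN}$ of $\theta$ on $B(0,l)$.

We now prove (2.4). For $N=\mathfrak l^2$ it follows from hypotheses 1 and 3, with the better constant $\eta_l=C\Gamma l^{3/2}$. Then $|\nabla^2\theta_N|\le\rho^{-0.53}$. Proceed along the values of $N$ for which $\rho$ is squared at each step. Since $e^{-cN}$ is smaller than any fixed power of $\rho$, each approximation gives (2.4) at the next scale. By interpolation, consecutive approximations differ by a negligible amount in $C^2$. This proves (2.4) at all scales. It also shows that each matrix $A$ is within $\rho_0^{0.3}$ of $\nabla\bar u$ and of $\nabla u$, so the cocycles are interchangeable.

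Finally, sum the differences $\theta_{2N}-\theta_N$ over dyadic $N\ge Cj$, interpolating between orders $0$ and $2j$. This gives $|\nabla^j\theta|_*\le j!^s$. ∎

**Remark 3.** Once $\theta$ is known to be bounded in $C^2$, the construction of $\theta_N$ only needs $\rho_0N^{1-s}\le\Gamma^{-C}$, and initial data within $e^{-N}$ of a function obeying the Gevrey bounds up to order $N$. The initial time may then depend on $N$.

### 2.3. A pendulum with growing gravity

**Lemma 2.3.** *On $-\mathfrak l^4\le\tau\le\tau_1\le\gamma t_*$ consider*
$$Z'=p+a_1,\qquad p'=e^\tau\sin Z+a_2,\tag{2.5}$$
*where $a_1,a_2$ are odd in $(Z,p)$ and at most $\gamma^{1/3}$ in $C^{j_1+1}$ for $|Z|+|p|\le\gamma^{-1/k}$. Let $\mathbf n(\tau)$ be the covector transported by the linearization at $0$, with $\mathbf n(0)=\frac\pi{4K_1(2)}dp$. Suppose $|\mathbf n(\tau_1)|\ge\gamma^{-k/3}$. Take $\xi$ with $\mathbf n(\tau_1)\cdot\xi=1$ and $|\xi|\lesssim|\mathbf n(\tau_1)|^{-1}$.*

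*For $|\eta|\le\gamma^{-k/20}$, the solution equal to $\eta\xi$ at $\tau_1$ satisfies, at $\tau=-\mathfrak l^4$ and for $j\le j_1$,*
$$\big|(\langle\eta\rangle\partial_\eta)^j\big(p-\tfrac2\pi\operatorname{arcsinh}\eta\big)\big|\le\gamma^{1/4},\qquad|(\langle\eta\rangle\partial_\eta)^jZ|\lesssim1 .$$

*Proof.* First let $a_1=a_2=0$. With $x=2e^{\tau/2}$ the equation is $Z_{xx}+Z_x/x=\sin Z$.

We use the following theorem of McCoy, Tracy and Wu [MTW]. For $|\lambda|<1/\pi$, the solution of $\psi''+\psi'/x=\frac12\sinh2\psi$ with $\psi\sim2\lambda K_0(x)$ at infinity satisfies $\psi\sim-\frac2\pi\arcsin(\pi\lambda)\log x$ at $0$.

The limit of $x\psi'$ at $0$ is analytic in $\lambda$, and we put $\psi=iZ/2$. It follows that the solution $Z_\eta\sim-\frac4\pi\eta K_0(x)$ has $p(-\infty)=\frac2\pi\operatorname{arcsinh}\eta$. This holds first for small $\eta$, and then for all real $\eta$ by analyticity.

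Let $\mathfrak m(\tau)=\min(1,\langle\eta\rangle e^{-x})$. We claim that the backward fundamental matrix along $Z_\eta$, from $\tau'$ to $\tau$, is $\lesssim\mathfrak m(\tau)/\mathfrak m(\tau')$. The norm $e^\tau\delta Z^2+\delta p^2$ shows that it is always $\lesssim e^{x'-x}$. The quantity $E=x^2(Z_x^2/2-1+\cos Z)$ vanishes at infinity and satisfies
$$-E_x=2x(1-\cos Z).$$
Hence $|Z_x|\ge2|\sin(Z/2)|$, and the claim holds as long as $|Z|\le\pi$.

Suppose $|Z|$ reaches $\pi$ at a large value $x_0$. For $x<x_0$ use $|Z|$ as the independent variable, and set $w=x|Z_x|\le Cx_0$. Then
$$\frac{dE}{d|Z|}=\frac{2x^2(1-\cos Z)}w,\qquad\frac{d\log x}{d|Z|}=-\frac1w,\qquad w^2=2E+2x^2(1-\cos Z).$$
In the unknowns $(E/x_0^2,\log x)$ the Jacobian of this system is $O(x_0^2/w^3)$. While $x\ge x_0/2$, the $j$-th turn has $E\ge cjx_0$. It therefore contributes $O(1/j)$ to the integral of the Jacobian, and it lasts $O(\log(2+x_0/j))$ in $x$. So there are about $x_0$ such turns, and afterwards $w\ge cx_0$. The total integral down to $x=1$ is $O(\log x_0)$. Since $x_0\lesssim1$, the claim follows.

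Now restore $a_1$ and $a_2$. Going backwards from $\tau_1$, the motion is linear up to negligible errors until $|\mathbf n|=|\mathbf n(\tau_1)|^{1/2}$. At that time it agrees with $Z_\eta$ up to a relative error $\lesssim\gamma^{1/3}$. By oddness, the perturbation along $Z_\eta$ is $\lesssim\gamma^{1/3}\mathfrak m$. Variation of constants and the claim bound the difference by $\lesssim\gamma^{1/3}\mathfrak m$. The same argument applies inductively to $(\langle\eta\rangle\partial_\eta)^j$. ∎

### 2.4. Solving backwards in time

Fix $s'\ge20s$, assume $\alpha\le1/(10s')$, and put $[w]_\tau=\sup_j\tau^j\|\nabla^jw\|_{L^2}/j!^{s'}$.

**Lemma 2.4.** *Let $\theta$ solve (1.1) on $[0,T_1]$, with $T_1\le\Gamma$ and $\nu T_1\le1$. Assume that $|\nabla^j\theta|+|\nabla^ju|\le\Gamma^jj!^{s+1}$ for $j\ge1$, and that all cocycles along particle paths are at most $\Gamma$. Let $\tau\ge1$ and let $H$ be large, with $\Gamma^C\tau\le H^{s'/4}$ and $\int\|\nabla\theta\|_\infty dt\le H/100$.*

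*If $[w_1]_{\Gamma^C\tau}\le e^{-H}$, there is a solution $\theta+w$ on $[0,T_1]$ with $w(T_1)=w_1$ and $[w(t)]_\tau\le e^{-H/2}$.*

*Proof.* Let $X(t,a)$ be the flow of $u$, and let $\mathsf D$ denote derivatives in the label $a$. These commute with $\partial_t+u\cdot\nabla$. The $j$-fold commutator of $\mathsf D$ with $R$ or $\Lambda^\alpha$ has kernel $(\partial_a+\partial_b)^j\mathcal K(X(a)-X(b))$. This has the same singularity and leading parity as $\mathcal K$, and it is integrable at infinity. So it maps $H^{1/2}$ to $L^2$ with norm at most $\Gamma^{Cj}j!^{s+2}$.

Put
$$\lambda_i=\max(i,H/100)^{s'}/\tau',\qquad M_j=e^{-H}\lambda_1\cdots\lambda_j,$$
where $\tau'$ is intermediate between $\tau$ and $\Gamma^C\tau$. Then $\lambda_j\ge\Gamma^Cj^{2s+8}$. Consequently, for bounds of the form $M_j$, passing between $\nabla^j$ and $\mathsf D^j$ costs $(C\Gamma)^j$. In particular $\|\mathsf D^jw_1\|_2\le M_j$.

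We estimate $\mathsf D^jw$ in $L^2$, starting from
$$(\partial_t+u\cdot\nabla)w+Rw\cdot\nabla\theta+Rw\cdot\nabla w+\nu\Lambda^\alpha w=0 .$$
Relative to $M_j$, the terms contribute the following growth rates.

* The top order part of $Rw\cdot\nabla\theta$ gives $\|\nabla\theta\|_\infty$.
* Commutators and lower order terms give $o(1/\Gamma)$, by the lower bound on $\lambda_j$.
* The diffusion gives at most $\nu(\Gamma\lambda_{j+1})^\alpha\le\nu\max(j,H)^{1/2}$, by interpolation.
* The top order part of the quadratic term cancels. The rest gives at most $je^{-H/2}$, by the Leibniz rule and the monotonicity of $\lambda_i$.

Hence $\|\mathsf D^jw\|_2\le e^{\max(j,H)/10}M_j$, which implies the stated bound. The estimates are uniform if the kernel of $\Lambda^\alpha$ is truncated near $0$. The truncated equation can be solved backwards, and we pass to the limit. ∎

## 3. The pseudo-solution

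### 3.1. The filament and its marginal mode

Let $\Theta_\infty(y)=(\operatorname{arcsinh}y)^k$. Let $\chi_*$ be a standard even cutoff, equal to $1$ for $2\gamma^\epsilon\le|y|\le\ell^3$ and supported in $\gamma^\epsilon\le|y|\le2\ell^3$. An even function $\Theta$ is *admissible* if
$$\Theta(0)=0,\qquad\Theta'=\chi_*\Theta_\infty'\,(1+g),\qquad|(y\partial_y)^jg|\le\gamma^{1/6}\quad(j<j_1).$$
Its velocity is $(0,U)$, where
$$U(y)=\frac1\pi\int_0^\infty\Theta'(x)\log\Big|\frac{x+y}{x-y}\Big|\,dx .\tag{3.1}$$
Thus $S:=U'(0)$ is comparable to $1$, and $\gamma^\epsilon\lesssim|U|\lesssim1$ on $\operatorname{supp}\Theta'$. Put $V=\Theta'/U\ge0$, $\Lambda_\kappa=(\kappa^2-\partial_y^2)^{1/2}$, $J=\operatorname{sign}y$ and
$$\mathcal B_\kappa=V^{1/2}\Lambda_\kappa^{-1}V^{1/2},\qquad Q_\kappa=|U|^{1/2}(1-\mathcal B_\kappa)|U|^{1/2}.$$
A perturbation $|\Theta'|^{1/2}h\,e^{i\kappa z}$ solves the linearized inviscid equation when $\partial_th+i\kappa JQ_\kappa h=0$. We write $Q^e$ and $Q^o$ for the restrictions of $Q_\kappa$ to even and odd functions.

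**Lemma 3.1.** *(a) $Q^o\gtrsim\gamma^\epsilon\min(\kappa^2,1)$.*

*(b) There is $m_*$, comparable to $1$, with the following properties. For $\kappa\ge m_*/4$, all eigenvalues of $\mathcal B_\kappa$ except the largest are at most $4/5$. The largest decreases in $\kappa$ and crosses $1$ at $m_*$ with slope comparable to $1$. Its eigenfunction is even and positive.*

*Proof.* (a) On odd functions $\Lambda_0^{-1}$ has a positive kernel, and $\Lambda_0^{-1}(VU)=U$. Schur's test gives $\mathcal B_0\le1$. On bounded frequencies, $\Lambda_0^{-1}-\Lambda_\kappa^{-1}\ge c\min(\kappa^2,1)\Lambda_\kappa^{-1}$. The remaining frequencies contribute at most $1/2$ to $\mathcal B_\kappa$. This proves (a).

(b) As $\gamma\to0$, $\mathcal B_\kappa$ converges in norm to the operator of $\Theta_\infty$, so we consider that profile. Put $\mathsf u=\operatorname{arcsinh}y$, and let $\pi_k(\mathsf u)$ be the probability density proportional to $\mathsf u^{k-1}/\sinh\mathsf u$. It is log-concave. By (3.1),
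$$V\,dy=\frac\pi2\,\frac{\pi_k\,d\mathsf u}{\int_{\mathsf u}^\infty\pi_k+O(k^{-1/2})},\qquad yV\le C .$$
Choose $\mathsf u_0$ to the left of the maximum so that $\pi_k(\mathsf u_0)=2b^2$, where $b=(\log\pi_k)'(\mathsf u_0)$. By Stirling's formula, $b\to0$ and $b^2k\to\infty$ as $k\to\infty$. Let $\kappa\in[e^{-\mathsf u_0},4e^{-\mathsf u_0}]$.

The odd part of $\mathcal B_\kappa$ tends to $0$. For $\mathsf u\le\mathsf u_0+1/b$ this follows from Schur's test and $yV\le Cb^2$. For larger $\mathsf u$ it follows from $V/\kappa\le Ce^{-1/b}$.

The even part minus the odd part is the positive operator with kernel $\frac2\pi K_0(\kappa(x+y))$ on $L^2(\mathbb R_+,V\,dy)$. In the variable $w=b(\mathsf u_0-\mathsf u)$ it converges, together with its trace, to the operator with kernel $2\min(w,w')$ on $L^2(e^{-w}dw)$. Log-concavity provides the domination. The limit has trace $2$, and the test function $w$ shows that its largest eigenvalue is at least $5/4$. So the others are at most $3/4$.

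Since $\partial_\kappa\mathcal B_\kappa<0$ and $\mathcal B_\kappa$ has a positive kernel, (b) follows. ∎

### 3.2. The growing wave

For a family $\Phi_t$ of area preserving maps, let $u_\Phi$ be the velocity of the flow obtained by applying the shear flow and then $\Phi_t$. It transports $\theta_w=\Theta\circ\Phi_t^{-1}$ exactly.

**Lemma 3.2.** *There are $m=m_*+O(\gamma^{2-C\epsilon})$ and odd area preserving maps $\Phi_t$, $t\le t_*$, with the following properties.*

1. *$\Phi_t$ is the identity for $|y|\le\gamma^\epsilon/2$, for $|y|\ge\gamma^{-C_K}$ and for $|z|\ge L$.*
2. *In $C^3$, $\Phi_t-\mathrm{id}$ is $\chi(z/L)$ times a first harmonic in $mz$ of size $\lesssim\gamma^{2-C\epsilon}e^{\gamma t}$, plus a remainder $\lesssim\gamma^{3-C\epsilon}e^{\gamma t}$.*
3. *Up to a remainder of the same size, $R(\theta_w-\Theta)=\nabla^\perp\big(\gamma^2e^{\gamma t}\chi(z/L)\varphi(y)\cos mz\big)$. Here $\varphi$ is even and bounded, and $Sm^2\varphi(0)=1$.*
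4. *Outside $\{|y|\le\gamma^\epsilon,\ |z|\le L\}$, the field $R\theta_w-u_\Phi$ is at most $\gamma^{3K}e^{\gamma t}$ in $L^2\cap L^\infty$.*

*Proof.* Put $c=\lambda/(i\kappa)$ and split $h=h_e+h_o$ into even and odd parts. The equation $(\lambda+i\kappa JQ_\kappa)h=i\kappa J\mathsf F$ becomes
$$ch_o+Q^eh_e=\mathsf F_e,\qquad ch_e+Q^oh_o=\mathsf F_o.\tag{3.2}$$
Eliminating $h_o$ gives
$$\big(Q^e-c^2(Q^o)^{-1}\big)h_e=\mathsf F_e-c(Q^o)^{-1}\mathsf F_o.\tag{3.3}$$
By Lemma 3.1 there is a unique $m$ near $m_*$ for which the lowest eigenvalue of $Q^e+\gamma^2m^{-2}(Q^o)^{-1}$ vanishes. This gives a mode with $\lambda=\gamma$, whose odd part is smaller than its even part by a factor $\gamma^{1-C\epsilon}$. For $\lambda=j\gamma$ with $j\ge2$, the operator in (3.3) is $\gtrsim\gamma^2$. For $|\kappa|\ge2m$ we have $Q_\kappa\gtrsim\gamma^\epsilon$.

Let $\Phi_t$ be the time one flow of $\nabla^\perp\mathcal H$, where $\mathcal H=\sum_{j=1}^{20K}e^{j\gamma t}\mathcal H_j$. Each $\mathcal H_j$ is a trigonometric polynomial in $mz$ whose harmonics have the parity of $j$. The stream function of $R\theta_w-u_\Phi$ is
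$$\Lambda^{-1}(\Theta'\partial_z\mathcal H)-\partial_t\mathcal H-U\partial_z\mathcal H+\mathcal N(\mathcal H),$$
where $\mathcal N$ collects the terms of degree at least two in the Lie series. We make it vanish, order by order, for $\gamma^\epsilon\le|y|\le2\ell^3$.

Take for $\mathcal H_1$ the mode above, normalized as in property 3. At each later order we solve (3.2). We then recover $\mathcal H_j$ by dividing by $\lambda+i\kappa U$ and cutting off outside that range of $y$. Up to factors $\gamma^{-C\epsilon}$, this costs $\gamma^{-2}$ for the first harmonic, $\gamma^{-1}$ for the mean, and $1$ for the other harmonics. The mean of each term of $\theta_w-\Theta$ is a $y$-derivative, so $\Lambda^{-1}$ is harmless on it. By induction, in Sobolev norms built on $\gamma^\epsilon\partial_y$,
$$\mathcal H_j\lesssim\gamma^{(j+3)/2-Cj\epsilon}\quad(j\text{ odd}),\qquad\mathcal H_j\lesssim\gamma^{(j+4)/2-Cj\epsilon}\quad(j\text{ even}).$$
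Fewer than $j_1$ derivatives of $\Theta$ are used, and the remainder is at most $\gamma^{9K}e^{\gamma t}$.

Now multiply $\mathcal H$ by $\chi(z/L)$. The total error becomes $(\gamma^{9K}L^{1/2}+\gamma^{-C}L^{-1/2})e^{\gamma t}$. The same estimates hold with the weight $\langle y\rangle^{1/4}$, at a cost $\gamma^{-C_K}$. So we may also cut off in $y$. ∎

We switch the wave on smoothly during $[-W/2,-W/2+1]$, and take $\Phi_t=\mathrm{id}$ before that.

### 3.3. Control of the linearized equation

The filament will lie in the linear flow
$$A(t)x=(-\mu x_1,\ \sigma x_1+\mu x_2),\qquad\frac\gamma P\le\mu\le\frac{\gamma^{1/2}}P,\quad\sigma\asymp\frac1P,\quad|\sigma'|\le\gamma^{1/4}\mu\sigma .\tag{3.4}$$
Its thickness $d$ satisfies $d'=-\mu d$ and $d(0)=1$. Define $t_1<t_0$ by $d(t_1)=P^{c_1}$ and $d(t_0)=P^2$. At level $0$ we take instead $A=0$, $d=1$ and $t_1=t_0=-W$.

From now on $(y,z)=(x_1/d,\,x_2d)$. In these coordinates the shear is $d(U+\sigma dy)\partial_z$, and $\Lambda^{-1}$ becomes $d\Lambda^{-1}_{\kappa d^2}$. We define $u_\Phi$ with this shear and set
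$$\mathcal Lr=\partial_tr+u_\Phi\cdot\nabla r+Rr\cdot\nabla\theta_w .$$

We use a weight $\omega(t)$ with $\log\omega$ continuous and convex. For $t\ge-T$, $\log\omega=\gamma t/2$. On $[-W,-T]$ its slope grows linearly from $\gamma/8$ to $\gamma/4$. For $t\le-W$ it is constant. In particular $\omega(t_0)\le e^{-G}$.

**Proposition 3.3.** *For each $\mathsf F$ there is a solution of $\mathcal Lr=\mathsf F$ on $[t_0,t_*]$ such that $r(t_0)$ has frequencies at most $P^C$ and*
$$\sup_t\|r/\omega\|_{L^2}\le\gamma^{-C}\|\mathsf F/\omega\|_{L^2(t\ge-T)}+P^C\|\mathsf F/\omega\|_{L^2(t\le-T)} .$$
*It is linear in $\mathsf F$, even when $\mathsf F$ is even, and continuous in the coefficients.*

*Proof.* Compose with $\Phi_t$ and subtract the solution of the pure transport equation with zero data. The remaining force is $\Theta'$ times an $L^2$ function. So we may look for $r=|\Theta'|^{1/2}h$, and the operator becomes $\partial_t+J\partial_z(dQ(t)+\mathcal P)$, where
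$$Q(t)=|U+\sigma dy|-|\Theta'|^{1/2}\Lambda^{-1}_{\kappa d^2}|\Theta'|^{1/2}.$$
The symmetric operator $\mathcal P$ comes from conjugating $\Lambda^{-1}$ by $\Phi_t$, and it has order $-1$. By Lemma 3.2, it has a part of size $\gamma^{2-C\epsilon}e^{\gamma t}$ which shifts $\kappa$ by $\pm m+O(\gamma)$, and a remainder of size $\gamma^{3-C\epsilon}e^{\gamma t}$.

By duality, apart from the frequency restriction, it suffices to prove the following. If $h$ vanishes at $t_0$ and $t_*$, and $g=\partial_th+J(dQ+\mathcal P)\partial_zh$, then
$$\|\omega h\|_{L^2(t\ge-T)}\le\gamma^{-C}\|\omega g\|_{L^2},\qquad\|\omega h\|_{L^2}\le P^C\|\omega g\|_{L^2}.\tag{3.5}$$

*Step 1: short intervals, without $\mathcal P$.* Let $h$ be supported in a subinterval of $[-2W,t_*]$ of length $T'\in[T,4(WT)^{1/2}]$, and let $\beta\in[\gamma/8,\gamma]$. We claim that, for each $\kappa$,
$$\|e^{\beta t}h\|\lesssim\gamma^{-C\epsilon}\,T'\,\mathsf w(\kappa)\,\|e^{\beta t}g\| .\tag{3.6}$$
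Here $\mathsf w=1/\gamma$ for $|\kappa|<m/3$. Otherwise $\mathsf w=1/(\gamma+\Delta)$, with $\Delta=\min(1,||\kappa|-m|)$.

The nonlocal coupling with the region $|y|>P$ has norm $\lesssim P^{-1/2}$. For $|\kappa|\le1/\gamma$, freezing the remaining coefficients produces an error $\gamma^{-C}T'/P$. Both errors can be absorbed, because $q$ is large. For $|\kappa|\ge2m$ the form $Q$ is coercive, and (3.6) is an energy estimate.

For the other $\kappa$, take the Fourier transform in time. By the uncertainty principle we may discard the frequencies $|\operatorname{Im}\lambda|<c/T'$. For the remaining ones, $|\operatorname{Im}c^2|\gtrsim|c|/(|\kappa|T')$. We take the imaginary part of (3.3) tested against $h_e$. We also use the consequence of (3.2)
$$\big(c^2-(Q^o)^{1/2}Q^e(Q^o)^{1/2}\big)(Q^o)^{1/2}h_o=(Q^o)^{1/2}(c\mathsf F_e-Q^e\mathsf F_o).$$
With Lemma 3.1(a), these give
$$\|h\|\lesssim\gamma^{-C\epsilon}T'\big(|\kappa|^{-1}+|\lambda|^{-1}\big)\|g\| .$$
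If $|\kappa|\le\gamma^{1+\epsilon}$ we use a Neumann series instead. If $|\kappa|\ge m/3$, $\Delta\ge\gamma$ and $|\lambda|\le\gamma^{2\epsilon}\Delta$, we invert $Q$ directly by Lemma 3.1(b). This proves (3.6).

*Step 2: late times.* Take $T'=4T$ and restore $\mathcal P$. Put $a(\kappa)=\gamma+\min(|\kappa|,1)$ and $\mathsf N=T\mathsf wa$. By (3.6), $ah$ is bounded by $\gamma^{-C\epsilon}\mathsf N$ times the force. The term $\mathcal P\partial_zh$ is controlled by $ah$.

We always have $\mathsf N\lesssim\gamma^{-2}$. If $\kappa-\kappa'=\pm m+O(\gamma)$ and $|\kappa|\ge|\kappa'|$, then $|\kappa|\ge m/3$ and $\gamma+\Delta(\kappa)\gtrsim a(\kappa')$. Hence
$$\mathsf N(\kappa)\mathsf N(\kappa')\lesssim\gamma^{-3}.$$
In the norm $\|\mathsf N^{-1/2}ah\|$ the two parts of $\mathcal P$ therefore contribute $\gamma^{1/2-C\epsilon}$ and $\gamma^{1-C\epsilon}$, and they are absorbed. Apply this with $\beta=\gamma/2$, after cutting $h$ off on $[-3T,-2T]$. We obtain
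$$\|\omega h\|_{L^2(t\ge-T)}\le\gamma^{-C}\|\omega g\|+e^{-c\mathfrak l^4}\|\omega h\| .$$

*Step 3: intermediate times.* Let $\tau\in[-W,-T]$ and $T''=(WT)^{1/2}$. Cut $h$ off on $T''\le|t-\tau|\le2T''$, and apply (3.6) with the exponential weight tangent to $\omega$ at $\tau$. This weight is at most $\omega$ everywhere, and at most $e^{-c\mathfrak l^4}\omega$ where the cutoff varies. The term containing $\mathcal P$ is bounded by Step 2 for $t\ge-T$, and is negligible before. Thus $\omega\|h(\tau)\|\le P^C\|\omega g\|+e^{-c\mathfrak l^4}\|\omega h\|$.

*Step 4: early times.* On $[t_0,-W]$ the weight is constant and $\mathcal P=0$. Subtract from $h$ the pure transport of $g$ with zero data. The new force carries the factor $|\Theta'|^{1/2}$, so it can be multiplied by $|U+\sigma dy|^{1/2}$ at a cost $P^C$. By Duhamel's formula, the same is true of $h$.

Both $\sigma d$ and $|\kappa|d^2$ decrease in time. Hence, with $r=|\Theta'|^{1/2}h$,
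$$\frac d{dt}\langle Qh,h\rangle\le-2\mu(\kappa d^2)^2\langle\Lambda^{-3}_{\kappa d^2}r,r\rangle+2|\langle Qh,g\rangle| .$$
Let $\mathsf H=\sup\|h\|$ and $P^{-C}\le|\kappa|\le1/\gamma$. Since $h(t_0)=0$,
$$\mathcal D:=\int\langle\Lambda^{-3}_{\kappa d^2}r,r\rangle\,dt\le P^C\big(\|h(-W)\|^2+\mathsf H\|g\|\big).$$
On the other hand, Duhamel's formula and interpolation give
$$\mathsf H\le P^C\Big(\int\|\Lambda^{-1}_{\kappa d^2}r\|\,dt+\|g\|\Big)\le P^C\big(\mathcal D^{1/3}\mathsf H^{1/3}+\|g\|\big).$$
So $\mathsf H\le P^C(\|h(-W)\|+\|g\|)$. For smaller $|\kappa|$ this follows from Gronwall's inequality, and for larger $|\kappa|$ from the coercivity of $Q$. Steps 2–4 prove (3.5). We choose the solution of least norm.

*Step 5: the frequency restriction.* Propagate the part of $r(t_0)$ with $|\kappa|>1/\gamma$ by the equation without $\mathcal P$. It grows by at most $P^C$, and the error it creates, divided by $\omega$, is exponentially small. Propagate the remaining part with $y$-frequency above $P^{C'}$ by pure transport. Its relative error is $P^{C-C'}$. Subtract both pieces from $r$ and sum a Neumann series. ∎

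Let $\varpi=\exp(-\langle(y,z)/\ell^{1.05}\rangle)$, and let $\mathcal L_\ell$ be $\mathcal L$ with $R_\ell$ in place of $R$. Since $\|\Theta'\|_{L^2}\lesssim1$, the operator $\varpi^{-1}\mathcal L_\ell\varpi-\mathcal L$ has norm at most $\ell^{-1/3}$ on $L^2$. Hence **Proposition 3.3 also holds for $\mathcal L_\ell$, with $r/\varpi$ and $\mathsf F/\varpi$ in place of $r$ and $\mathsf F$.**

### 3.4. Using the pseudo-solution to control the solution

Level $n$ has a length unit $\delta_n$, a time unit $1/\Omega_n$, an amplitude unit $\delta_n\Omega_n$ and a rotating frame. We normalize $\theta(t,0)=0$. The function $\theta$ solves (1.1), except that at the time $t_0$ of each level it is increased by a *jump*
$$\chi(x/\ell^{1.1})\,\varpi\,\mathsf g_n,\qquad\mathsf g_n\text{ even},\quad\|\mathsf g_n\|_{L^2}\le\omega(t_0),\quad\operatorname{supp}\hat{\mathsf g}_n\subset B(0,P^C).\tag{3.7}$$
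Put $\tilde z=\gamma^3P^{-4}z$. Since $G\ge P^{1/2}$, the jump belongs to $\mathcal G$ for the Euclidean norm of the coordinates $(y,\tilde z)$. The jumps of later levels are supported within $\gamma^{k/2}$ of the origin.

The **hypotheses at level $n$** are $\nu\le P^{-c_4}$ and the four conditions below. They are assumed up to some time $t^\sharp\le t_*$.

**(H1) Surroundings.** There is a set $\mathcal Z_n\supset B(0,\ell^2)$, transported by the flow, such that each particle of $\mathcal Z_n$ stays within $\ell$ of a *reference curve* $x(t)$. Each reference curve comes with a trace free matrix $|A(t)|\le1$, whose cocycle obeys $|F(\tau,t)|\le\gamma^{-2}d(\tau)/d(t)$ for $\tau\le t$. Moreover
$$\begin{aligned}
|\theta(x+h)-\theta(x)|+|u(x+h)-x'-Ah|&\le\gamma^{-2}&&(|h|\le\ell^{10}),\\
|\theta(x+h)-\theta(x)|&\le P^{-1/2}|h|&&(|h|\ge\ell^{10}),\\
|(u-R_{\ell^3}\theta)(x+h)-x'-Ah|&\le\gamma^{-2}/\ell&&(|h|\le\ell^2).
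\end{aligned}$$
The origin is a reference curve, with $A$ as in (3.4).

**(H2) Regularity.** At $t_1$, and at $t_0$ before the jump, $\theta\in\mathcal G(\gamma^{-2s}|h|/d)$ on each $B(x(t),\ell^4)$. Around the origin, $\theta\in\mathcal G(\gamma^{-s}(|h_1|+\gamma^3|h_2|)/d)$. At level $0$ the last norm is replaced by $\gamma^{-s}(|h_y|+|h_{\tilde z}|)$; at the other levels the two coincide at $t_0$.

**(H3) One-dimensionality.** At $t_1$, each ball $B(x(t_1),\ell^4)$ has a normal direction with the following property. Let $\Theta^\flat$ be the restriction of $\theta$ to the normal line through $x(t_1)$, extended as a function of the normal coordinate. Then $\theta-\Theta^\flat$ is within $e^{-N}$ of a function $r_0$ with $\|r_0\|_N\le1/\ell$, where $N=P^4$ and $\iota=s$. The underlying norm is as in (H2) in the normal direction and is $|h|/\ell$ in the tangential direction. At the origin the normal coordinate is $y$, and there is an admissible $\Theta$ with $\|\Theta^\flat-\Theta\|_{C^2(|y|\le\ell^3)}\le P^{-c_1/2}$.

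**(H4) Flatness.** There are an odd function $Y$, transported by the flow, and a function $\bar Y(y)$ such that the following hold at $t_0$, before the jump, on the unit ball of the coordinates $(y,\tilde z)$:
$$|Y-\bar Y|\le P^{-1/2},\qquad\|\bar Y-\operatorname{arcsinh}\|_{C^{j_1}}\le\gamma^{1/5},\qquad|\nabla^jY|\le2\gamma^{-s^2(j-1)}\quad(1\le j\le10k).$$
Write $\theta=\mathcal F(Y,\tilde z)$. Then $|\partial_{\tilde z}\mathcal F|\le P^{-c_4/2}$, the derivatives of $\mathcal F(\cdot,0)$ of orders $k+2,\dots,2k$ are at most $1$, and
$$\mathcal F(Y,0)=Y^k+\sum_{j=2,4,\dots,k}a_jY^j+O(Y^{k+2}),\qquad|a_j|\le P^{-c_4/5}.\tag{3.8}$$

**The background.** Fix a reference curve. Transport $\Theta^\flat$ by $Ah$, and put $U^\flat=R_{\ell^3}\Theta^\flat$. Then $r=\theta-\Theta^\flat$ solves an equation of type II with $l=\ell$, $\Gamma=P^{Cc_1}$ and
$$e=(R_{\ell^3}-R_\ell)r+(u-R_{\ell^3}\theta-x'-Ah).$$
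The source $f$ consists of $-e\cdot\nabla\Theta^\flat$ and terms of size $\nu\ell^C$.

Test (1.1) against a function $\phi$ transported by $Ah$. By (H1) and (H3),
$$|\langle r,\phi\rangle|\le P^{Cc_1}\|\nabla\phi\|_{L^1}+2\ell^{-1}\|\phi\|_{L^1}.$$
Apply this to the kernel of $R_{\ell^3}-R_\ell$ and to its derivatives. We find $\|e\|_N+\|f\|_N\le P^{Cc_1}/\ell$.

Lemma 2.1 now gives $b=\Theta^\flat+\tilde r$ on $B(x(t),\ell^{3/2})$, with $\|\tilde r\|_{N/2}\le\ell^{-9/10}$. It also gives
$$|\theta-b|\le e^{-P^3}\quad\text{at distance at least }\ell^{1.2}\text{ from the origin.}\tag{3.9}$$

**The choice of the jump.** Around the origin define
$$v=\theta-b-(\theta_w-\Theta),\qquad v^\circ=\chi(x/\ell^{1.45})(1-\zeta)v .$$
The cutoff $\zeta$ is supported in $\{t\ge-1/\gamma,\ |y|\le\gamma^\epsilon/2,\ |z|\le8L\}$. It equals $1$ on $\{t\ge0,\ |y|\le\gamma^\epsilon/4,\ |z|\le7L\}$.

Let $\mathsf F=\mathcal L_\ell v^\circ$. Let $\tilde{\mathsf F}(t)$ be the $L^2$ projection of $\mathsf F(t)$ onto the convex set
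$$\|\mathsf F/\varpi\|_{L^2}\le\gamma^{2K}\omega\quad(t\ge-T),\qquad\|\mathsf F/\varpi\|_{L^2}\le P^{-K}\omega\quad(t<-T).\tag{3.10}$$
Proposition 3.3 gives $\tilde v$ with $\mathcal L_\ell\tilde v=\tilde{\mathsf F}$ and $\|\tilde v/\varpi\|_{L^2}\le\gamma^{2K-C}\omega$. We call the jump *consistent* if $\mathsf g_n=\tilde v(t_0)/\varpi$.

Let $\mathcal Z_{n+1}$ be the set of particles that lie in $\{|y|\le4\gamma^{1-1/k},\ |z|\le4L\}$ at time $-T$.

**Proposition 3.4.** *Assume the hypotheses at level $n$ and that its jump is consistent. Then the following hold on $[t_0,t^\sharp]$.*

*(a) $|v|\le(\gamma^K\omega)^{1/2}$ on $B(0,\ell^{1.4})$.*

*(b) For $t\ge-T$, $|\theta|\lesssim(|y|+\gamma)^k$ on $\{|y|\le1/4,\ |z|\le10L\}$. The set $\mathcal Z_{n+1}$ stays in the box $\mathcal S=\{|y|\le5\gamma^{1-1/k},\ |z|\le5L\}$.*

*(c) On $\mathcal Z_n$, excluding $\mathcal Z_{n+1}$ when $t>0$, we have $\theta\in\mathcal G(P^C|h|)$ and $|\nabla\theta|\le\gamma^{-3s}/d$. The cocycles there are at most $P^C$.*

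*(d) At time $-T$, on $B(0,\ell)$, $\theta\in\mathcal G(|\cdot|_*)$ with $|h|_*\lesssim\gamma^{-s}(|h_1|+\gamma^2|h_2|)$.*

*Proof.* We assume $|v|\le(\gamma^K\omega)^{1/4}$ up to some time, deduce (b)–(d) up to that time, and then prove (a).

*Flatness.* On $[t_0,-T]$ particles near the origin change their coordinate $y$ by at most $1/P$. Afterwards they change it by $\lesssim\gamma$, by Lemma 3.2. Along a particle path, diffusion changes $\theta$ by at most $\nu\ell^C$. So (b) follows from (H4). In particular, $|v|\lesssim P^{-c_1/2}$ on $\{|y|\le2\gamma^\epsilon,\ |z|\le10L\}$.

*Regularity.* Away from the origin, and near the origin up to time $-T$, apply Lemma 2.2 with $\bar\theta=b$, $\Gamma=P^C$ and $\rho_0=P^{-C}$. The velocity of $b$ is a linear field plus a shear along transported lines, up to an error $\ell^{-1/2}$. Its cocycle is therefore at most $P^C$. This proves (c) in those regions.

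For (d) we use Remark 3. If $N\ge P^{1/4}$, we start at $t_0$. If $N<P^{1/4}$, we start at $-T-N^2/\gamma$, with data $b$ and $\Gamma=(N/\gamma)^C$. In the coordinates $(y,\tilde z)$ the cocycle is $I+O(\gamma)$. So in both cases we obtain the norm in (d), at all the particles not covered by (3.9).

For $t\ge-T$, apply Lemma 2.2 with $\bar\theta=\theta_w$, $\Gamma=\gamma^{-C}$ and $\rho_0=\gamma^{s+1}$. We must check that the cocycle is at most $\gamma^{-C}$. The variational equation has the form
$$\delta y'=a\,\delta z+O(\gamma^{3/2})\delta y,\qquad\delta z'=(U'+o(1))\delta y+O(\gamma^{3/2})\delta z,\qquad|a|\lesssim\gamma^2 .$$
Up to time $0$ the bound follows from Gronwall's inequality, because the main part of $a$ is at most $C\gamma^2e^{\gamma t}$.

A particle outside $\mathcal Z_{n+1}$ either stays away from the wave or has $|z'|\gtrsim\gamma^{1-1/k}$. In the second case, integration by parts in $\cos mz$ gives $|\int a\,dt|\lesssim\gamma^{1+1/k}$. In the unknowns $\delta y-(\int a\,dt)\delta z$ and $\delta z/T$, all coefficients other than the shear then have time integral $\lesssim\gamma^{1/k}$. This proves (c). It also gives $|\nabla^2v|\le\gamma^{-Cs}$ on the support of $v^\circ$ for $t\ge-T$.

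By interpolation, on that support $|\nabla v|\le\gamma^{K/10}$ for $t\ge-T$. For $t\le-T$, $|\nabla v|$ is smaller than any power of $\gamma$.

*The error.* The functions $\theta$ and $b$ solve the same equation (2.3). Subtracting, $\mathsf F$ consists of the following terms.

1. The residual of the wave, and $\nabla v$ multiplied by the error in its velocity. These are supported in $B(0,2\ell)$. By Lemma 3.2 and flatness, their norm is $\lesssim\gamma^{3K}e^{\gamma t}$ for $t\ge-T$, and at most $P^Ce^{\gamma t}$ before.
2. Terms linear in $v$ and $\nabla v$ that come from $b-\Theta$ and from $\nu$. Their coefficients are at most $P^{-c_1/3}$. By (c), on small balls, $\|\nabla(\theta-b)\|_{L^2}$ is at most $P^{Cs}\|\theta-b\|_{L^2}+e^{-P^2}$, the norm on the right being taken on the doubled ball.
3. The quadratic term $R_\ell v\cdot\nabla v$.
4. Terms from the cutoffs. Those from $\zeta$ are at most $1/P$ and occur only for $t\ge-1/\gamma$. Those from $\chi$ are at most $e^{-P^2}$, by (3.9).

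Write $v^\circ=\tilde v+v_1$. All the operators have range at most $\ell$. Hence $\mathsf F$ is the sum of a function satisfying (3.10) and a function of norm at most $\|v_1\|_{L^2}+\ell^2e^{-P^2}$. This number therefore bounds $\|\mathsf F-\tilde{\mathsf F}\|_{L^2}$.

Now $\mathcal L_\ell v_1=\mathsf F-\tilde{\mathsf F}$, and consistency gives $\|v_1(t_0)\|_{L^2}\le e^{-P^2}$. The time interval has length $\lesssim P/\gamma$, so Gronwall's inequality gives $\|v_1\|_{L^2}\le e^{-P^2/2}$. Thus $\|v^\circ\|_{L^2}\le\gamma^{3K/2}\omega$. Interpolation, together with flatness on $\operatorname{supp}\zeta$, proves (a). ∎

### 3.5. The next filament

A subscript $+$ refers to level $n+1$. We continue to work in the units of level $n$.

**Proposition 3.5.** *Under the assumptions of Proposition 3.4, the hypotheses hold at level $n+1$, except possibly for the bound on $a_j$ in (3.8). The new length unit is $\delta_f=\gamma^k/P_+$, and the new amplitude unit is $\mathfrak z^k$ with $\mathfrak z\asymp\gamma$. Moreover*
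$$a_{j,+}=\mathfrak z^{\,j-k}a_j+g_j,\qquad|g_j|\le P^{-c_4/4}.\tag{3.11}$$

*Proof.* The new time unit is comparable to $1/P_+$. Since $\alpha$ is small, $\nu_+\le\nu P_+^{-1/2}\le P_+^{-c_4}$.

*The cat's eye.* Let $\bar u=u-R_{\gamma^\epsilon/4}\theta$. Near $\mathcal S$, its derivatives up to order $j_1+1$ are given by Lemma 3.2 and Proposition 3.4(a). In the variables
$$\tau=\gamma t,\qquad Z=mx_2,\qquad p=mSx_1/\gamma,$$
its flow is (2.5), with a factor $\chi(x_2/L)$ in front of $\sin Z$.

Let $\mathbf n(t)$ be the covector of Lemma 2.3, written in the coordinates $x$. Put $\delta(t)=1/|\mathbf n(t)|$ for $t\ge0$, and $\delta(t)=\delta(0)$ for $t<0$. Up to powers of $\mathfrak l$, $\delta(t)$ equals $\gamma\exp(-2e^{\tau/2})$. The norm $e^\tau\delta Z^2+\delta p^2$ shows that, along any curve near $\mathcal S$, the cocycle of $\nabla\bar u$ obeys
$$|F(t',t)|\lesssim\gamma^{-1}\delta(t')/\delta(t)\qquad(-T\le t'\le t).\tag{3.12}$$

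The first axis of the new frame is parallel to $\mathbf n(t)$, and $d_+=\delta/\delta_f$. The whole time interval of level $n+1$ lies in $(0,t_*)$. On it $-\delta'/\delta\asymp\gamma\mathfrak l$, and the shear in the new frame is $S+o(1)$.

To obtain (3.4) it remains to show $|\partial_t\nabla\bar u(t,0)|\le\gamma^2$. Insert $\partial_t\theta=-\operatorname{div}(u\theta)-\nu\Lambda^\alpha\theta$ and integrate by parts, which gives a kernel decaying like $|x|^{-4}$. On $|x|\le L$, replace $\theta$ by $\theta_w$, whose time derivative is $O(\gamma^{3-C\epsilon})$. By (H1), the region $|x|\ge L$ contributes $\lesssim\gamma^{-4}L^{-2}+P^{-1}$.

*Proof of (H1).* By flatness and the old (H1), for $x$ near $\mathcal S$,
$$|\theta(x+h)-\theta(x)|\lesssim\gamma^{k-1}+\min(|h|^k,\gamma^{-C}|h|).\tag{3.13}$$
So the scales between $l$ and $\gamma^\epsilon$ contribute $\lesssim\gamma^{k-1}/l+\gamma^{\epsilon(k-1)}$ to $\nabla u$. For $l\le\gamma$, the scales below $l$ contribute $\lesssim\gamma^{k-1}$ to $u$. As reference curves take the paths of $u-R_l\theta$ with $l=\ell_+^3\delta_f$, and take $A=\nabla\bar u$ along them. Since $\epsilon k\gg c_2M$, (H1) follows from (3.12) and (3.13).

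*The backward flow.* Consider the points $|x|\le\ell_+^4\delta_f$ at a time $t\in[t_{1,+},t_{0,+}]$, and put $\eta=\mathbf n(t)\cdot x$. Going backwards, the flow of $\bar u$ is linear up to negligible errors until $\delta=\gamma^{k/2}$. By then, points with the same $\eta$ have merged, also up to negligible errors.

Hence their position at time $-T$ under this flow is $\bar X(\eta)+O(\gamma^{k/4})$, where $\bar X$ is described by Lemma 2.3. By (3.12) and (3.13), the true position is
$$\bar X(\eta)+O\big(\gamma^{-C}P_+/d_+(t)\big).\tag{3.14}$$

*Proof of (H2).* Divide $[-T,t_{0,+}]$ into $O(k)$ intervals, on each of which $\delta$ changes by at most a factor $\gamma$. On each, apply Lemma 2.2 with length unit $\delta$, with $\bar\theta$ constant, $\Gamma=\gamma^{-C}$ and $\rho_0=\gamma^{s+C}$. This is allowed by (3.13), because $\gamma^{k-1}/\delta\le\gamma^{-1}/P_+$.

Starting from Proposition 3.4(d), we obtain Gevrey regularity for a norm
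$$\lesssim\gamma^{-s}(|\tilde h_1|+\gamma^2|\tilde h_2|)+\gamma^{5-s}|h|/\delta(t),\qquad\tilde h=F(-T,t)h .$$
By (2.2), $\nabla u-\nabla\bar u=O(P^{-1/2})$, so (3.12) also holds for the true cocycle. This gives the first part of (H2).

Around the origin, Lemma 2.3 gives more. If $h$ is normal and of length $\delta(t)$, then $|\tilde h_1|\lesssim\gamma$ and $|\tilde h_2|\lesssim1$. If $h$ is tangential and of length $\delta(t)$, then $|\tilde h|\le P^{-1/3}$. This gives the second part, with a factor $\gamma^{1/2}$ to spare.

*Proof of (H3).* Start at the time when $\delta=\ell_+^{20}\delta_f$, and reach $t_{1,+}$ in $O(c_2)$ steps, each with cocycle at most $P^2$. In each step apply Lemma 2.1, type I, with $g=0$, $A=\nabla\bar u$, $\iota=s$ and $N$ a large multiple of $P_+^4$. Choose ranges that decrease by a factor $P^{Cs}$ at each step and end at $\ell_+^{100}\delta_f$.

By (3.13) we may take $\eta\lesssim P^{Cs}\gamma^{k-1}$. The smallness condition holds because $c_1\gg s$. After each step we restore the amplitude $\gamma^{k-1}$ by (2.2).

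The flow preserves area, so the final norm has an axis of length at least $\ell_+^{19}\delta_f$. At the origin the $x_2$-axis has this property. Taking this axis as the tangential direction proves the first part of (H3).

For the second part put
$$\mathfrak z=\frac{2\gamma\bar Y'(0)}{\pi mS},\qquad Y_+=Y/\mathfrak z,\qquad\bar Y_+(\eta)=Y_+(-T,\bar X(\eta)).$$
Near the origin, $Y(-T)$ is within $P^{-1/4}$ of $\bar Y$ in $C^{j_1}$, by interpolation. So Lemma 2.3 gives
$$|(\langle\eta\rangle\partial_\eta)^j(\bar Y_+-\operatorname{arcsinh}\eta)|\lesssim\gamma^{1/4}\qquad(j\le j_1).$$
By (3.8), $\mathfrak z^{-k}\mathcal F(\mathfrak z\bar Y_+,0)$ equals $\bar Y_+^k(1+O(\gamma))$ plus a negligible polynomial in $\bar Y_+$. Multiplying its derivative by $\chi_*$ defines an admissible $\Theta_+$. By (3.14) at $t_{1,+}$ and interpolation, it approximates $\Theta^\flat$ as required.

*Proof of (H4).* The bound on $Y_+-\bar Y_+$ is (3.14) at $t_{0,+}$.

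Let $\Psi$ be the backward flow from the new unit ball of $(y,\tilde z)$ to the old one. The estimates above give $|\nabla\Psi|\lesssim\gamma$. The regularity of $u$ and the variational equations give $|\nabla^j\Psi|\le\gamma^{-Csj}$ for $j\le10k$. On $[t_0,-T]$ we use here that $\theta-b$ is negligible, and that the velocity of $b$ has time integral $O(\gamma)$ in the coordinates $(y,\tilde z)$. The chain rule now reproduces the bounds on $\nabla^jY$.

In the coordinates $(Y,\tilde z)$, the map $\Psi$ has the form $(Y,\tilde z)\mapsto(\mathfrak zY,\Psi_2)$. Conservation of area gives $|\partial_{\tilde z}\Psi_2|\le\gamma^{2k}P^C$. Moreover, $\mathcal F_+-\mathfrak z^{-k}\mathcal F\circ\Psi$ is due only to diffusion and to the jump, and it is at most $\nu\gamma^{-Csk}$ in $C^1$. Therefore
$$|\partial_{\tilde z}\mathcal F_+|\le\gamma^{k/2}P^{-c_4/2}+\nu\gamma^{-Csk}\le P_+^{-c_4/2}.$$

Finally write $\mathcal F_+(Y,0)=\mathfrak z^{-k}\mathcal F(\mathfrak zY,0)+g(Y)$. Then $|g|\lesssim\gamma^{-k}P^{-c_4/2}$ and $\|g\|_{C^{10k}}\le\gamma^{-Cs^2k}$. By interpolation, $\|g\|_{C^{2k}}\le P^{-c_4/4}$. This gives (3.11). The derivatives of the first term of orders $k+2,\dots,2k$ gain a factor $\mathfrak z^2$, which completes (H4). ∎

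## 4. Blow-up

Suppose that every even datum in $H^\infty$ has a global smooth solution. Solutions then depend continuously on their data on bounded time intervals. We work in the units of level $0$, with $\nu=P_0^{-c_4}$, and start at time $-W_0$ from
$$\theta=\chi(x/\ell_0^{20})\Big(Y^k+\sum_{j=2,4,\dots,k}a_jY^j\Big),\qquad Y=\operatorname{arcsinh}x_1,\qquad|a_j|\le P_0^{-c_4/5}.\tag{4.1}$$
As long as (2.1) holds, the hypotheses at level $0$ hold with $\mathcal Z_0=\mathbb R^2$ and $A=0$. Indeed, (H1) follows from the maximum principle, and the others are read off from (4.1).

Let $\mathsf t_n$ denote the time $t_0$ of level $n$. These times lie in a fixed bounded interval.

**Proposition 4.1.** *For each $N$ there are coefficients $a_j$ and jumps (3.7) at $\mathsf t_0,\dots,\mathsf t_{N-1}$ such that the conclusions of Propositions 3.4 and 3.5 hold at all levels $n<N$, up to time $\mathsf t_N$.*

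*On $[\mathsf t_n,\mathsf t_{n+1}]$, the solution satisfies the derivative and cocycle bounds of Lemma 2.4 with $\Gamma_n=\gamma_n^{-C_M}$, and*
$$\int_{\mathsf t_n}^{\mathsf t_{n+1}}\|\nabla\theta\|_{L^\infty}dt\le\gamma_nG_{n+1}.\tag{4.2}$$

*Proof.* The parameters $(a,\mathsf g_0,\dots,\mathsf g_{N-1})$ range over a convex set. It is compact for locally uniform convergence, because the $\mathsf g_n$ have bounded frequencies. We define a continuous map of this set into itself.

Let $\mathcal C_n$ be the closed set of parameters for which, up to time $\mathsf t_n$, we have $\|\theta\|_{C^{1/2}}\le P_0^4$ and the estimates of Section 3 hold at the earlier levels. On $\mathcal C_n$, the time $\mathsf t_n$, the units, the frame, the profile and the numbers $g_j^{(n-1)}$ of (3.11) depend continuously on the parameters. Extend the time, the units, the frame and the $g_j^{(n-1)}$ to all parameters by Tietze's theorem, keeping their bounds. Inductively, this defines a solution with jumps for every parameter.

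On $\mathcal C_n$ we construct $\tilde v$ as in Section 3.4. To make sure that (3.4) holds up to $t_*$, we first truncate $\mu$ and $\sigma'/\sigma$ to the ranges required there. The function $b$ is a finite Picard iterate, so it is always defined. Because of the projection (3.10), $\tilde v(t_0)/\varpi$ always satisfies the conditions in (3.7). This is the new $\mathsf g_n$, and we extend it off $\mathcal C_n$ by Dugundji's theorem. The new coefficients are
$$a_j=-\sum_{n<N}(\mathfrak z_0\cdots\mathfrak z_n)^{k-j}g_j^{(n)} .$$
Schauder's theorem gives a fixed point.

At this fixed point, consider the largest time interval, ending no later than $\mathsf t_N$, on which $\|\theta\|_{C^{1/2}}\le P_0^4$. On it (2.1) holds at every level. We argue by induction on $n$.

If the conclusions hold at the levels below $n$, then the parameter lies in $\mathcal C_n$ and the truncations are inactive. So the jump of level $n$ is consistent. By (3.11), the coefficients at level $n$ are
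$$-\sum_{n\le i<N}(\mathfrak z_n\cdots\mathfrak z_i)^{k-j}g_j^{(i)},$$
and these obey (3.8). Hence Propositions 3.4 and 3.5 apply at level $n$.

At a time in $[\mathsf t_n,\mathsf t_{n+1}]$, the plane is covered by the sets $\mathcal Z_i\setminus\mathcal Z_{i+1}$, $i\le n$, and by $\mathcal Z_{n+1}$. On the former we use Proposition 3.4(c). On the latter we use the proof of (H2), which also gives $|\nabla\theta|\le\Omega_n$ there once the cat's eye has formed. This proves the derivative and cocycle bounds. It also bounds the integral in (4.2) by $P_n\gamma_n^{-4s}$. Since $G_{n+1}\ge P_n\gamma_n^{2q-K}$, (4.2) follows.

Finally, let $\delta_{i+1}\le|h|\le\delta_i$. Use the gradient bounds outside the convex box $\mathcal S$ of level $i$, and flatness inside it. We get
$$|\theta(x+h)-\theta(x)|\le\gamma_i^{-Cs}\Omega_{i+1}|h|\le P_0^3|h|^{1/2},$$
because $k\gg M$. The same holds for $|h|\le\delta_{n+1}$. So the Hölder bound improves, and the interval reaches $\mathsf t_N$. ∎

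**Proof of Theorem 1.1.** Fix $N$ and let $\theta$ be given by Proposition 4.1. Put $\tau_n=\prod_{i<n}\Gamma_i^C$, so that $\tau_n\le\gamma_n^{-C_M}$. Choose $s'$, depending only on $M$, so large that for all $n$:

* $\tau_{n+1}\le(G_{n+1}/4)^{s'/4}$;
* the $n$-th jump has norm $[\,\cdot\,]_{\tau_n}\le e^{-G_n/2}$.

Both are possible because $G_n\ge P_n^{1/2}$. We require $\alpha_0\le1/(10s')$.

We now construct an exact solution $\theta^N=\theta+w$, with no jumps. Take $w=0$ on $(\mathsf t_{N-1},\mathsf t_N]$, and go backwards one interval at a time. At the right end of $(\mathsf t_n,\mathsf t_{n+1})$, the value of $w$ is the jump at $\mathsf t_{n+1}$ plus the correction coming from the later intervals. Hence
$$[w]_{\tau_{n+1}}\le e^{-G_{n+1}/2}+e^{-G_{n+2}/8}\le e^{-G_{n+1}/4}.$$
By (4.2), Lemma 2.4 continues the solution to $\mathsf t_n$, with $[w]_{\tau_n}\le e^{-G_{n+1}/8}$.

The solution $\theta^N$ is even, and its initial datum is bounded in every $H^j$ uniformly in $N$. By Proposition 3.4(a) at level $N-1$,
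$$\|\nabla\theta^N(\mathsf t_N)\|_{L^\infty}\ge c\,\Omega_{N-1}\longrightarrow\infty .\tag{4.3}$$

The initial data are also tight in $L^2$. To see this, fix $n$ and let $\mathsf m(t)=\|(1-\chi(x/\varrho))w\|_{L^2}$. On the first $n$ intervals, the equation for $w$ and its Gevrey bound give
$$|\mathsf m'|\le C\|\nabla\theta\|_{L^\infty}\mathsf m+C\nu\,\mathsf m\log^{1/2}(1/\mathsf m)+o(1)$$
as $\varrho\to\infty$, uniformly in $N$. The jumps have bounded supports, and $\mathsf m(\mathsf t_n)\le e^{-G_n/4}$. By (4.2) and Osgood's lemma, $\mathsf m(\mathsf t_0)\le e^{-G_n/8}$ for large $\varrho$. Since $n$ is arbitrary, tightness follows.

A subsequence of the initial data therefore converges in every $H^j$ to an even function in $H^\infty$. By assumption its solution is global. By continuous dependence, $\nabla\theta^N$ is then bounded along the subsequence, on the fixed time interval containing all the $\mathsf t_N$. This contradicts (4.3).

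So some even datum in $H^\infty$ has a finite maximal time of existence. The divergence of $\int\|\nabla\theta\|_{L^\infty}dt$ is the usual continuation criterion [CMT], whose proof is unaffected by the diffusion. ∎
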